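\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\dvol}{\operatorname{dvol}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Finite-volume ends of Einstein four-manifolds}
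\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider Einstein four-manifolds of finite volume and bounded
curvature, with no assumption on their shape at infinity. If every limit
at infinity has dimension at most two, we show that each end is a real
hyperbolic, complex hyperbolic or Sol cusp. In the remaining case we
identify the three-dimensional limits, and show that the thin part is
modeled on $H^2\times H^2$ outside of a set of negligible relative volume.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the geometry at infinity of complete Einstein
four-manifolds of finite volume. Such manifolds appear when a sequence of
Einstein metrics on a closed four-manifold degenerates
\cite{Anderson1,Cheeger-Tian}, much as cusped surfaces appear at the
boundary of the moduli space of curves.

In dimensions two and three an Einstein metric has constant curvature, and
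the Margulis lemma describes its finite-volume ends. In dimension four
there are several kinds of examples. There are the cusps of real and
complex hyperbolic manifolds. There are the cusps of Hilbert modular
surfaces and the ends of products of hyperbolic surfaces, which are both
modeled on $H^2\times H^2$. There are also the K\"ahler-Einstein metrics
on complements of divisors \cite{Kobayashi}. The problem is to decide what
the Einstein equation by itself forces. Anderson raised it in
\cite[Section 6]{Anderson2}, where he noted how little is known about such
ends and asked which graph manifolds occur as their cross-sections.

Most work on Einstein cusps starts from a model at infinity. This is so
for the rigidity theorem of Biquard \cite{Biquard}, the Hitchin-Thorpe
inequality of Dai-Wei \cite{Dai-Wei} and the recent constructions of
Li-Liu \cite{Li-Liu}. The closest result to ours is in work of Cheeger and
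Tian, reported as being in progress in \cite[Section 1.1]{Lott2}. It says
that an end which is asymptotic to a ray approaches a real or complex
hyperbolic cusp. The goal of the present paper is to do without any such
hypothesis. The cross-sections may then have unbounded diameter, and the
number of collapsing directions may vary from place to place.

We need some terminology. A {\em cusp region} is a connected noncompact
metrically complete Riemannian four-manifold $(E,g)$, with compact and
possibly empty boundary, which has $\Ric=-g$, finite volume and bounded
sectional curvature. By \cite[Theorem 0.8]{Cheeger-Tian}, the last
condition can be replaced by $\int_E|\Rm|^2\dvol<\infty$. A {\em limit at
infinity} is a pointed Gromov-Hausdorff limit of $(E,x_i)$ with
$x_i\to\infty$. The size of a geodesic loop is its length plus the
distance from its holonomy to the identity. We write $\ell(x)$ for the
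least size of a nonconstant geodesic loop at $x$.

Let $S$ be one of $H^4$, $\C H^2$ and $H^2\times H^2$, scaled so that
$\Ric=-g$. A point of $E$ is {\em $\eta$-close} to $S$ if its curvature
tensor is within $\eta$ of that of $S$, in suitable orthonormal frames. An
end is {\em asymptotic} to $S$ if for each $\eta>0$ it has a neighborhood
whose points are all $\eta$-close to $S$.

\begin{theorem}\label{main}
Let $E$ be a cusp region.\\
1. Suppose that $E$ has no three-dimensional limit at infinity. Then $E$
has finitely many ends. Each has a neighborhood diffeomorphic to
$Y\times[0,\infty)$, and one of the following holds.
\begin{itemize}
\item[(a)] The end is asymptotic to $H^4$ and $Y$ is a flat manifold.
\item[(b)] The end is asymptotic to $\C H^2$ and $Y$ is an
infranilmanifold.
\item[(c)] The end is asymptotic to $H^2\times H^2$ and $Y$ is finitely
covered by a torus bundle over a circle with Anosov monodromy.
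\end{itemize}
2. Suppose that $E$ has a three-dimensional limit at infinity. Then there
is some $C<\infty$ so that every such limit is $\R\times\Sigma$, where
$\Sigma$ is a complete hyperbolic $2$-orbifold of area at most $C$. For
small $t>0$,
\[
C^{-1}t\le\vol\{\ell<t\}\le Ct.
\]
For each $\eta>0$, the set $E_\eta$ of points that are not $\eta$-close to
$H^2\times H^2$ satisfies $\int_{E_\eta}\ell^{-1}\dvol<\infty$. In
particular, $\vol(E_\eta\cap\{\ell<t\})=o(t)$.
\end{theorem}

All of the cases occur; see Examples \ref{ex1} and \ref{ex2}. Since
$H^2\times H^2$ has flat planes and is not half conformally flat, we
obtain the following.

\begin{corollary}
Suppose that a cusp region is anti-self-dual, or has sectional curvature
bounded above by a negative constant. Then it has finitely many ends, each
of type (a) or (b).
\end{corollary}

We now describe the steps of the proof. The local covers of $E$ converge
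at infinity to Einstein spaces with a nilpotent algebra of Killing fields,
whose dimension is one, two or three. Dimension three leads to an ordinary
differential equation, which is treated in Section \ref{three}.

Suppose that there are $k\in\{1,2\}$ collapsing directions, with orbits of
volume $\sigma^k$. Let $\rho$ be a distance function for the conformal
metric $\sigma^{-2}g$. In Section \ref{optical} we show that $\rho^k$ obeys
a Laplacian comparison whose equality case is $H^2\times H^2$. This is a
Riemannian counterpart of the focusing of light rays. When $k=1$ it is the
comparison known for static and substatic manifolds; see Reiris
\cite{Reiris} and Borghini-Fogagnolo \cite{BF}. The underlying Bochner
formula for the orbit volume was applied to collapse by Rong \cite{Rong},
Naber-Tian \cite{Naber-Tian} and Lott \cite{Lott2}.

The comparison holds on every limit space, so by itself it does not
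distinguish those that come from an end of finite volume. In Theorem
\ref{almost} we prove it on $E$, where the symmetry is only approximate,
with an explicit error term. The next result, Theorem \ref{growth}, says
that
\[
\int_E\big(\vol B(x,1)\big)^{-\theta}\dvol(x)<\infty
\qquad\text{for all }\theta<1.
\]
It allows us to sum the errors. In Theorem \ref{flux} we deduce that
$\triangle\rho^k$ has finite total mass in a suitable sense, which forces
the equality case at infinity.

Some problems remain. Part 2 of Theorem \ref{main} controls $E_\eta$ in
measure. We do not prove that $E_\eta$ is bounded, and we do not determine
the topology of $E$ in that case. Thus Anderson's question about
cross-sections is answered here only in the setting of part 1. We also do
not discuss rates of convergence.

\section{Conventions}

Throughout, $E$ is a cusp region. We ignore a compact neighborhood of
$\partial E$, so all covariant derivatives of the curvature are bounded.
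The letters $C$ and $c$ denote positive constants, which may depend on $E$
and change from line to line. We write $f\asymp f'$ if $cf\le f'\le Cf$.
Put $v(x)=\vol B(x,1)$. It tends to zero at infinity.

Fix a small $r_0>0$. The {\em local cover} at $x$ is the $r_0$-ball in
$T_xE$ with the metric $\exp_x^*g$. Its pseudogroup $\Gamma_x$ of deck
transformations acts freely.

Cover $E$ by balls $B_\alpha=B(x_\alpha,r_0/100)$ with uniformly separated
centers. We call them {\em cells}. Choose a subordinate partition of unity
$\{\phi_\alpha\}$ with uniformly bounded derivatives and with
$\phi_\alpha(x_\alpha)\ge c$. For a function $w$, we write $\sum w$ for
$\sum_\alpha w(x_\alpha)$.

A positive function $w$ is {\em tame} if $w(x)\asymp w(y)$ whenever
$d(x,y)\le1$. Then $\sum wv\asymp\int_Ew\dvol$. After replacing $w$ by the
comparable function $\sum_\alpha w(x_\alpha)\phi_\alpha$, we can assume
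that $\log w$ is smooth with bounded derivatives. A positive function $a$
on the set of cells is {\em $\lambda$-slow} if its values on intersecting
cells have ratio at most $e^\lambda$.

\section{Short loops and limits}\label{loops}

In this section we collect what we need about collapse with bounded
curvature. General references are \cite{Buser-Karcher,CFG,Fukaya1}.

Given $\gamma\in\Gamma_x$, write $\gamma(y)=y+K_\gamma(y)$ in normal
coordinates. Let $|\gamma|$ be the Euclidean norm of the $1$-jet of
$K_\gamma$ at the origin. An isometry is determined from its $1$-jet by an
ordinary differential equation. Hence for elements of small norm we have,
in each $C^m$-norm,
\begin{equation}\label{jets}
K_\gamma=O(|\gamma|),\quad {\mathcal L}_{K_\gamma}g=O(|\gamma|^2),\quad
K_{\gamma\gamma'}=K_\gamma+K_{\gamma'}+O(|\gamma||\gamma'|).
\end{equation}
In particular $|[\gamma,\gamma']|\le C|\gamma||\gamma'|$. If $\gamma$ and
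$\gamma'$ commute then
$[K_\gamma,K_{\gamma'}]=O(|\gamma||\gamma'|(|\gamma|+|\gamma'|))$.

Fix a small $\epsilon_0>0$ and put $\Lambda_0=\{1\}$. Given
$\gamma_1,\ldots,\gamma_j$ with $j\le3$, let $\Lambda_j$ be the set of
products $\gamma_1^{m_1}\cdots\gamma_j^{m_j}$ with
$|m_a||\gamma_a|\le\sqrt{\epsilon_0}$. Let $\gamma_{j+1}$ be an element of
least norm in $\Gamma_x-\Lambda_j$, provided that this norm is less than
$\epsilon_0$. Put $\ell_j(x)=|\gamma_j|$, or $\ell_j(x)=\epsilon_0$ if
$\gamma_j$ is not defined. Then $\ell_1\asymp\ell$.

By the commutator estimate, $\gamma_1$ commutes with all short elements
and $[\gamma_2,\gamma_3]\in\Lambda_1$, so short words can be reordered.
The jet of $\gamma_{j+1}$ has distance at least $\ell_{j+1}/3$ from the
span of the earlier jets. Otherwise, since $\frac19+\frac34<1$, we could
shorten $\gamma_{j+1}$ by multiplying it by an element of $\Lambda_j$.
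Thus the jets of the fields $K_{\gamma_j}/|\gamma_j|$ are uniformly
independent.

Suppose that $x_i\to\infty$. After passing to a subsequence, $(E,x_i)$
converges smoothly to a complete Riemannian groupoid
\cite[Section 5]{Lott1}, which we call a {\em limit} of $E$. (Such limits
were used at the infinity of K\"ahler cusps in \cite[Section 7]{LZ}.) Its
charts are limits of local covers, and its orbit space is the
Gromov-Hausdorff limit. The limits of deck transformations form a Lie
pseudogroup, whose Lie algebra is a locally constant sheaf $\fn$ of
nilpotent algebras of Killing fields \cite{Fukaya1}. If
$\gamma^{(i)}\in\Gamma_{x_i}$ and $0<|\gamma^{(i)}|\to0$ then
$K_{\gamma^{(i)}}/|\gamma^{(i)}|$ subconverges to a nonzero element of
$\fn$. The {\em rank} of the limit is $\dim\fn$.

Functions on a limit are always understood to be invariant. The Omori-Yau
maximum principle holds for them, since smoothed distance functions from
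$x_i$ converge to a proper function with bounded gradient and Hessian.

Integrals over cells also pass to the limit. Namely, choose a bump
function $\zeta_0$ on the local cover, equal to one on the ball of radius
$r_0/50$, and put $\zeta=\zeta_0/\sum_\gamma\zeta_0\circ\gamma$ over
$B_\alpha$. For a vector field $X$ on $E$, the integral
$\int_E\ip{\nabla\phi_\alpha}{X}$ equals the integral of
$\ip{\nabla(\zeta\phi_\alpha)}{X}$ over the local cover. The functions
$\zeta\phi_\alpha/v(x_\alpha)$ subconverge smoothly to a nonzero
nonnegative test function.

\begin{lemma}\label{local}
1. The functions $\ell_j$ are tame.\\
2. In a limit, the elements of $\fn$ that vanish at a given point form a
central subalgebra of dimension at most one. If $K_1,\ldots,K_k$ is a
basis of a subalgebra then $\omega=K_1\wedge\cdots\wedge K_k$ vanishes
exactly along a totally geodesic surface, possibly empty, on which
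$\nabla\omega$ has rank two.\\
3. The rank of a limit is the number of $j$ with $\ell_j(x_i)\to0$. It is
one, two or three, and the orbit space has the complementary dimension.\\
4. We have $v\asymp\ell_1\ell_2\ell_3$.
\end{lemma}

\begin{proof}
1. Moving the basepoint slightly changes norms by a bounded factor and
preserves uniform independence. By (\ref{jets}), $\Lambda_{j-1}$ does not
contain $j$ elements with uniformly independent jets.

2. If $K$ vanishes at a point then $\operatorname{ad}K$ is nilpotent, and
is skew for the norm of $1$-jets at that point. Hence $K$ is central. The
endomorphism $\nabla K$ is not invertible there. Otherwise $\exp(tK)$
would have a nondegenerate fixed point, and the deck transformations that
approximate it would have fixed points. Every two-dimensional abelian
subalgebra of ${\mathfrak{so}}(4)$ has invertible elements. So the
isotropy algebra is spanned by $K$, whose zero set is a surface. The other
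fields commute with $K$, so they are tangent to this surface. The
statement about $\omega$ follows.

3. The first statement follows from (\ref{jets}) and the uniform
independence. Since $v\to0$, the rank is positive. By part 2 the generic
isotropy is trivial. If the rank were four then a central field would have
constant length, contradicting
$\frac12\triangle|K|^2=|\nabla K|^2+|K|^2$.

4. By part 3, $\ell_4\ge c$. Hence the number of elements of norm less
than $c$ is comparable to $(\ell_1\ell_2\ell_3)^{-1}$. By packing in the
frame bundle, so is the multiplicity of $\exp_x$.
\end{proof}

From now on we replace the $\ell_j$'s and $v$ by their smoothings.

\section{Limits of rank three}\label{three}

In this section we describe the part of $E$ where $\ell_3$ is small. The
ordinary differential equations are classical. Their complete solutions
with maximal Heisenberg symmetry were classified by Cort\'es-Saha
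\cite{Cortes-Saha}.

\begin{lemma}\label{ode}
A limit of rank three has orbit space $\R$ or $[0,\infty)$. Its metric can
be written as $dr^2+\sum_{j=1}^3a_j(r)^2\vartheta_j^2$, with
left-invariant $1$-forms $\vartheta_j$, so that $c\le a_j'/a_j\le C$. In
the second case this inequality is asserted for $r\ge1$.

In the first case there is a function $q(r)\in[0,2]$, depending
continuously on the pointed limit, with $q'=pq(q-2)$ and $p\ge c$. The
limit is locally $H^4$ if $q=0$, and locally $\C H^2$ if $q=2$.
\end{lemma}

\begin{proof}
The orbit space is noncompact. Following a normal geodesic, we obtain a
solution on $\R$, or one on $(0,\infty)$ with a singular orbit at $r=0$.
We can take $d\vartheta_1=d\vartheta_2=0$ and
$d\vartheta_3=\kappa\,\vartheta_1\wedge\vartheta_2$. If $\kappa\ne0$ then
the Codazzi equation says that the center is a principal direction. So in
all cases the metric can be diagonalized. At a singular orbit we can
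assume that $a_3$ is the coefficient that vanishes, by Lemma \ref{local}.

Write the principal curvatures $a_j'/a_j$ as $p+w$, $p-w$ and $z$. Put
$J=a_1a_2a_3$ and $T=\kappa^2a_3^2/(2a_1^2a_2^2)$. The Einstein equations
are
\begin{gather*}
(Jp)'=(1-T)J,\qquad(Jz)'=(1+T)J,\qquad(Jw)'=0,\\
p^2-w^2+2pz=1-T/2.
\end{gather*}
Away from a singular orbit, the curvature bound and the Riccati equation
bound $p$, $w$ and $z$, and hence $T$. There is thus some $c>0$ so that
$z'\ge\frac12$ whenever $|z|\le c$. After reversing $r$ if necessary, we
have $z\ge c$ for large $r$. (With a singular orbit $Jz$ is positive, and
no reversal is needed.)

Put $b=\sqrt{a_1a_2}$. The equations give
\[
\left(\frac{bp}{a_3}\right)'=-\frac{b}{a_3}\left(w^2+\frac T2\right).
\]
Thus $b$ is a positive concave function of the variable $\int a_3\,dr$,
which tends to $+\infty$. It follows that $p\ge0$. If $p$ vanished
somewhere then $p=w=T=0$ from there on, contradicting the last Einstein
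equation. So $p>0$, which also rules out a reflection symmetry.

If a solution on $\R$ had $z<c$ somewhere then $z\le-c$ near $-\infty$,
and the same argument would give $p<0$. Hence $z>0$ and $J$ tends to zero
at the left end, so $w=0$. The uniform lower bounds follow from the
compactness of the set of pointed limits of rank three.

For a solution on $\R$, put $q=T/p^2$. Using $T'=2(z-2p)T$, we find
\[
q'=pq(q-2),\qquad p'=\tfrac12-\tfrac32p^2\left(1+\tfrac q2\right).
\]
As $q$ is bounded, $q\le2$. If $q$ is constant then so is $p$, since it
is bounded and bounded away from zero on $\R$. When $q=0$ we get
$p=z=1/\sqrt3$, which is $H^4$. When $q=2$ we get $p=1/\sqrt6$, $z=2p$ and
$T=\frac13$, which is $\C H^2$.
\end{proof}

Along a normal geodesic, the $1$-jet of each element of $\fn$ therefore
decays exponentially as $r$ decreases. This has the following consequence
on $E$. There are $R<\infty$ and $t_0>0$ so that if $\ell_3(x)<t_0$ then
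$B(x,10R)$ is Gromov-Hausdorff close to a ball in $\R$ or $[0,\infty)$,
and moving a distance $R$ toward smaller $r$ at least halves each
$\ell_j$. To see the last assertion, note that the normalized limits of
$\gamma_1,\ldots,\gamma_j$ are independent in $\fn$. So their
continuations to the new point cannot all lie in the set $\Lambda_{j-1}$
of that point.

These oriented intervals fit together. Going downward, $\ell_3$ stays
small. Going upward, it eventually exceeds $t_0$. After decreasing $t_0$,
the set $\{\ell_3<t_0\}$ is thus covered by disjoint {\em tubes}. A tube
starts at a {\em mouth}, where $\ell_3\ge c$. It either closes up or goes
to infinity. It meets a bounded number of cells per unit of length, and at
distance $L$ from the mouth each $\ell_j$ is at most $Ce^{-cL}$ times its
value at the mouth. Summing a geometric series gives the next lemma.

\begin{lemma}\label{tubes}
Let $w=\ell_1^{b_1}\ell_2^{b_2}\ell_3$ with $b_1,b_2\in[0,1]$. If $a$ is
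$\lambda$-slow and $\lambda$ is sufficiently small then
$\sum_{\ell_3<t}aw\le Ct^c\sum aw$. The constants are independent of
$b_1$, $b_2$, $a$ and $t$.
\end{lemma}

\begin{theorem}\label{infinite}
An infinite tube is an end of type (a) or (b).
\end{theorem}

\begin{proof}
By Fukaya's fibration theorem \cite{Fukaya2}, the tube is diffeomorphic to
$Y\times[0,\infty)$ with $Y$ an infranilmanifold. All limits along it have
rank three and orbit space $\R$. Let $t$ be the distance from the mouth,
and let $q(t)$ be the value of $q$ at the basepoint of a nearest pointed
limit. As $t\to\infty$, on intervals of fixed length $q(t)$ approaches
solutions of $dq/dt=pq(2-q)$ with $p\ge c$. These increase by a definite
amount per unit of time while they lie in a compact subset of $(0,2)$. It
follows that $q(t)$ tends to $0$ or to $2$.

Suppose that it tends to $0$. The norm of any nontrivial short element,
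continued down the tube, is $e^{-(1+o(1))t/\sqrt3}$. The commutator
estimate then shows that short elements commute. Hence $Y$ is flat.
\end{proof}

\section{The optical equation}\label{optical}

In this section we derive the Laplacian comparison when the symmetry is
exact, and identify its equality case.

Let $k\in\{1,2\}$. Suppose that $\Ric=-g$ and that $K_1,\ldots,K_k$ are
commuting Killing fields. Put
\[
\sigma=|K_1\wedge\cdots\wedge K_k|^{1/k},\qquad u=\log\sigma,\qquad
Z=\{\sigma=0\}.
\]
Off $Z$, let $B$ be the local quotient and let $A$ be the O'Neill tensor.
For a horizontal vector $X$, put $|A_X|^2=\sum_i|A_Xe_i|^2$ and
$|A|^2=\sum_i|A_{e_i}|^2$, where $\{e_i\}$ is a horizontal orthonormal
frame. Let $L_X$ be the shape operator of the orbit. It has trace $kXu$
and trace-free part $L_X^\circ$. The formulas for a Riemannian submersion
\cite[(2.3)]{Lott2} give
\begin{gather}
\triangle u=\triangle_Bu+k|\nabla u|^2=1+\tfrac1k|A|^2,\label{bochner}\\
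\Ric_B(X,X)=-|X|^2+2|A_X|^2+|L_X|^2+k\Hess u(X,X).\notag
\end{gather}

Consider a geodesic of $\sigma^{-2}g_B$. Let $\nu$ be its $g_B$-unit
tangent vector and let a prime denote differentiation along $\nu$. Then
$\nabla_\nu\nu=-\nabla^\perp u$, so
$u''=\Hess u(\nu,\nu)-|\nabla^\perp u|^2$. Let $Y$ run over an orthonormal
basis of $\nu^\perp\subset TB$. From (\ref{bochner}),
\begin{multline}\label{focus}
\sum_Y\left(\sec_B(Y,\nu)+\Hess u(Y,Y)+(Yu)^2\right)\\
=2|A_\nu|^2+\tfrac1k|A|^2+|L_\nu^\circ|^2+(k-1)u''.
\end{multline}
If $\rho>0$ and $\rho'=1/\sigma$ then we also have
\begin{equation}\label{calculus}
\left(\frac{u'}{\sigma}+\frac1{\sigma^2\rho}\right)'
=\frac{u''}{\sigma}-\frac1\sigma\left(u'+\frac1{\sigma\rho}\right)^2.
\end{equation}

\begin{lemma}\label{equality}
Let $\rho$ be a smooth positive invariant function on an open set, with
$|\nabla\rho|=1/\sigma$. Suppose that $\rho^k$ is harmonic. Then $A=0$,
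$L_\nu^\circ=0$ and $u'=-1/(\sigma\rho)$, where $\nu=\sigma\nabla\rho$.
The level sets of $\rho$ are totally geodesic in $B$.
\end{lemma}

\begin{proof}
Let $I\!I$ and $H$ be the second fundamental form and mean curvature of
the level sets in $B$. They move with normal speed $\sigma$. By the
variation formula for $H$, the quantity $-\sigma(H/\sigma)'-|I\!I|^2$
equals the left-hand side of (\ref{focus}). Now
\[
\frac{\triangle\rho^k}{k\rho^{k-1}}
=\frac H\sigma+(k-1)\left(\frac{u'}\sigma+\frac1{\sigma^2\rho}\right).
\]
By (\ref{focus}) and (\ref{calculus}), its derivative along $\nu$ is
\[
-\frac1\sigma\left(|I\!I|^2+2|A_\nu|^2+\tfrac1k|A|^2+|L_\nu^\circ|^2
+(k-1)\Big(u'+\frac1{\sigma\rho}\Big)^2\right).
\]
The lemma follows.
\end{proof}

\begin{theorem}\label{rigid}
Suppose that $\sigma$ and $\rho$ are as in Lemma \ref{equality}, are
defined on all of a limit of $E$, and that $\sigma\rho$ is bounded. Then
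$\sigma\rho=\sqrt k$ and the limit is locally $H^2\times H^2$. The
gradient of $\log\rho$ is parallel on $B$. If $k=1$ then the level sets in
$B$ have curvature $-1$.
\end{theorem}

\begin{proof}
Put $Q=\sigma\rho=k/|\nabla\log\rho^k|$. By the gradient estimate for
positive harmonic functions, $Q\ge c$. From (\ref{bochner}) and Lemma
\ref{equality},
\[
\triangle\log Q=1-kQ^{-2}.
\]
The maximum principle gives $\sup Q^2\le k\le\inf Q^2$. Put
$r=\sqrt k\log\rho$. It has unit gradient and totally geodesic level sets
in $B$.

If $k=1$ then locally $g=dr^2+e^{-2r}dx^2+g_\Sigma$. This is a product, so
$g_\Sigma$ is hyperbolic. If $k=2$ then
$g=dr^2+dy^2+e^{-\sqrt2r}G_{ab}(y)dx^adx^b$, with $\det G$ constant. The
Einstein equations become $\partial_y(G^{-1}\partial_yG)=0$ and
$\Tr(G^{-1}\partial_yG)^2=4$. Thus
$G=\operatorname{diag}(e^{\sqrt2y},e^{-\sqrt2y})$ in a suitable basis. In
the coordinates $(r\mp y)/\sqrt2$ this is $H^2\times H^2$.
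\end{proof}

\section{The optical distance on the end}\label{distance}

In this section we construct $\rho$ on $E$ and show that $\rho^k$ is
superharmonic up to a controlled error.

Fix $k\in\{1,2\}$. Let $\Omega\subset E$ be an open set on which
$\ell_k/\ell_{k+1}$ tends to zero at infinity. We remove a large compact
set from $\Omega$. Put
\[
d(x)=d(x,E-\Omega),\qquad\delta=\ell_k,\qquad
s=(\ell_1\cdots\ell_k)^{1/k}.
\]
On the local cover at a point of $\Omega$, put
$\omega=K_{\gamma_1}\wedge\cdots\wedge K_{\gamma_k}$. The fields
$K_{\gamma_a}/|\gamma_a|$, $a\le k$, are Killing and commute, up to errors
$O(\delta)$. Because of the gap between $\ell_k$ and $\ell_{k+1}$, moving
the basepoint changes the generators by an element of $\GL(k,\Z)$. By
(\ref{jets}), it changes $\omega$ by a sign and by $O(\delta s^k)$.

Patch the functions $|\omega|^2$ with the partition of unity, and add a
large multiple of $\delta s^{2k}$. (Each local function is first averaged
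over the deck transformations, using the weights $\zeta$ of Section
\ref{loops}.) This gives a smooth function $\sigma>0$ on $\Omega$ with
\[
\sigma^{2k}=|\omega|^2+O(\delta s^{2k})\ \text{ in each }C^m,\qquad
\sigma^{2k}\asymp|\omega|^2+\delta s^{2k}.
\]
In particular $\sigma\le Cs$. For $\tau>0$, put
$U_\tau=\{\sigma\ge\tau s\}$.

On $\{\sigma^{2k}\ge\delta^{1/2}s^{2k}\}$ we likewise patch the spans of
the $K_{\gamma_a}$'s to a smooth distribution $\cV$. Choose a metric
$\widehat g$ with $\frac14g\le\widehat g\le g$ which, on
$\{\sigma^{2k}\ge2\delta^{1/2}s^{2k}\}$, is obtained from $g$ by halving
lengths in $\cV$. The purpose of the halving will be seen in
(\ref{halving}).

Call a sequence {\em deep} if $d(x_i)\to\infty$. Along a deep sequence the
normalized fields subconverge to a $k$-dimensional abelian subsheaf
$\fa\subset\fn$, and $\sigma/s(x_i)$ converges to the function $\sigma$ of
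Section \ref{optical}. Lemma \ref{local} and compactness give the
following property. Near any point of $\Omega$ where $|\omega|/s^k$ is
small, two components of $\omega/s^k$ are part of a coordinate system with
uniform bounds. If $r$ is the norm of this pair of components then
\begin{equation}\label{transverse}
\sigma\ge c\,s\,r^{1/k}.
\end{equation}

For $d(x)\ge1$, define
\[
\rho(x)=\inf\left(\frac1{s(y)}+\int_y^x\frac{dl}{\sigma}\right),\qquad
h=\rho^k.
\]
Here $dl$ is the arclength of $\widehat g$. The infimum is over points $y$
with $1\le d(y)\le4$, and over paths from $y$ to $x$ in $\{d\ge1\}$. It is
attained. If $d(x)>4$, the part of a minimizing path after its last visit
to $\{d\le4\}$ is a geodesic of $\sigma^{-2}\widehat g$. We call it a
{\em ray} to $x$. Along it, $\rho'=1/\sigma$.

\begin{lemma}\label{size}
We have $c\le s\rho\le C(1+\log^+(s/\sigma))$. In particular
$\sigma\rho\le C$. If $k=2$ then $s\rho$ is bounded, and is uniformly
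H\"older continuous on $\{d\ge3\}$.
\end{lemma}

\begin{proof}
A path of length at least one costs at least $c/s(x)$ on its last unit of
length. For a shorter path, $1/s(y)\ge c/s(x)$. This gives the lower
bound.

Fix a small $\tau_0$. If $x\notin U_{\tau_0}$, move from $x$ in the
direction of increasing $r$. After a distance $t$ we have
$(\sigma/s)^k\ge c\,(t+(\sigma/s)^k(x))$. So we reach $U_{\tau_0}$ at a
cost of at most $C(1+\log^+(s/\sigma))/s$ if $k=1$, and at most $C/s$ if
$k=2$. When $k=2$, the same construction joins points at a small distance
$t$ at a cost of at most $Ct^{1/2}/s$.

It remains to bound $s\rho$ on $U_{\tau_0}$. The sets $\{r=0\}$ have
codimension two. So a path of bounded length in $\{d\ge3\}$ can be pushed
away from them, after which its cost is at most $C/s$.

In the limit of a deep sequence $\sigma$ is unbounded, by (\ref{bochner})
and the maximum principle. Hence there is some $R<\infty$ with the
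following property. If $x\in U_{\tau_0}$ and $d(x)>R$ then $x$ can be
joined, at cost $C/s(x)$, to a point $x'\in U_{\tau_0}$ with
$s(x')\ge2s(x)$. We iterate this. As $s$ is bounded, we eventually reach
$\{d\le R\}$, from which we can go to $\{d\le4\}$. The costs form a
geometric series.
\end{proof}

Since $\sigma\rho\le C$, along a ray we have $(\log\rho)'\ge c$. Thus for
every $z$ on a ray to $x$,
\begin{equation}\label{expo}
\rho(z)\le e^{-c\,d(x,z)}\rho(x).
\end{equation}

\begin{lemma}\label{avoid}
For each $\tau>0$ there is some $\tau'>0$ so that every ray to a point of
$U_\tau$ lies in $U_{\tau'}$, except for its first unit of length.
\end{lemma}

\begin{proof}
Suppose that $k=1$ and put $w=s\rho$. By Lemma \ref{size}, when $w$ is
large we have $w'\ge s/\sigma-Cw\ge ce^{w/C}-Cw>0$. Since $w$ is bounded
at the endpoint, it is bounded on the whole ray. On the other hand,
$\sigma/s$ is uniformly Lipschitz. So the unit of length that precedes a
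point costs at least $c\,s^{-1}\log(s/\sigma)$, evaluated at that point.
The claim follows.

Suppose that $k=2$ and that the claim fails. The bad points stay a
definite distance from the endpoints. After passing to a limit around
them, we obtain a continuous invariant function $\rho$ with
$|\nabla\rho|\le1/\sigma$ off $Z$, and a Lipschitz curve with an interior
point on $Z$. By Fatou's lemma, almost every point of the curve is off
$Z$. By lower semicontinuity, the increase of $\rho$ along any subarc is
at least the length of its projection in $\sigma^{-2}g_B$.

Near $Z$, the quotient by $\fa$ is a half-plane with metric
$dr^2+f^2dy^2$, where now $r\ge0$ is the distance to $Z$. Also
$\sigma=r^{1/2}f_1$. Here $f$ and $f_1$ are smooth and positive. So
$f/\sigma$ is strictly decreasing in $r$ for small $r$. Take a short
subarc that meets $Z$ and has its endpoints off $Z$. Replacing $r$ by
$\max(r,\epsilon)$, with $\epsilon$ small, strictly shortens its
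projection. This contradicts $|\nabla\rho|\le1/\sigma$.
\end{proof}

Put $m=s^{-k}v\asymp\ell_{k+1}\cdots\ell_3$. Given $\kappa>0$, define a
tame function on $E$ by
\begin{equation}\label{error}
\eps(x)=e^{-\kappa d(x)}+\sup_{z\in E}\delta(z)e^{-\kappa d(x,z)}.
\end{equation}
It tends to zero along deep sequences.

\begin{theorem}\label{almost}
For each $\tau>0$ there are $\kappa>0$ and $C<\infty$ with the following
property. If $d(x_\alpha)\ge C$ and $\phi\ge0$ is a Lipschitz function
with support in $B_\alpha\cap U_\tau$ then
\[
\int_E\ip{\nabla\phi}{\nabla h}\dvol\ge
-C\,\eps(x_\alpha)\,m(x_\alpha)\,\sup(\phi+|\nabla\phi|).
\]
\end{theorem}

\begin{proof}
Consider a ray from $y$ to a point $x\in U_{\tau/2}$ near $B_\alpha$. By
(\ref{expo}), it leaves any given compact set for good after a bounded
length. By Lemma \ref{avoid}, after we discard an initial piece of bounded
length, it lies in $U_{\tau'}$ and $\delta$ is small on it in terms of
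$\tau'$.

By varying the last part of the ray, we see that at each of its points
$\rho$ has a smooth upper barrier with Hessian at most $C/s$ and
differential $\xi=\sigma^{-1}\widehat g(\nu,\cdot)$. In particular $\rho$
is semiconcave near $B_\alpha\cap U_\tau$, with constant $C/s$. On a local
cover, $\rho$ is invariant under $\gamma_a^{\pm1}$. The barrier therefore
gives $|\xi(K_{\gamma_a})|\le C|\gamma_a|^2/s$. Thus $\nu$ is orthogonal
to $\cV$ up to $O(\delta)$, and $d\rho|_\cV=O(\delta/s)$.

Let $\{Y\}$ be a $\widehat g$-orthonormal frame of $(\cV+\R\nu)^\perp$
along the ray which is parallel for the induced connection. Use the
variations $\exp(tY)$ of $\widehat g$. The sum of the second variation
integrands of $\int dl/\sigma$ is $I/\sigma$, where
\[
I=\sum_Y\left(|(\nabla_\nu Y)^\cV|^2-\sec(Y,\nu)-\Hess u(Y,Y)
-(Yu)^2\right)+O(\delta).
\]
Here $u=\log\sigma$ and everything is computed with $\widehat g$.

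This is a pointwise expression. Near a given point, use the flows of the
normalized fields from a transversal to define coordinates. Freezing the
coefficients of $g$ along the transversal changes $g$ by $O(\delta)$ in
$C^3$ and makes the symmetry exact. So we can evaluate $I$ by the formulas
of Section \ref{optical}, with an error $O(\delta)$. Since vertical
lengths were halved,
\begin{equation}\label{halving}
|(\nabla_\nu Y)^\cV|^2-\sec(Y,\nu)
=\tfrac14|A_\nu Y|^2+\tfrac34|A_\nu Y|^2-\sec_B(Y,\nu),
\end{equation}
where the norms on the right are those of $g$. By (\ref{focus}),
\[
I\le-(k-1)u''+C\delta.
\]

Cut off the fields $Y$ on the first unit of length that we retained, at a
cost of $C/s(y)$. Suppose that $\rho$ is twice differentiable at $x$, as
it is almost everywhere. We obtain
\[
\sum_Y\Hess\rho(Y,Y)\le\frac C{s(y)}-(k-1)\int\frac{u''}\sigma\,dl
+C\int\delta\,d\rho.
\]
The eikonal equation gives $\Hess\rho(\nu,\nu)=-u'/\sigma$. On
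$\cV^\perp$, the Hessians of $\rho$ for $g$ and $\widehat g$ differ by
$O(\delta/s)$. Using (\ref{calculus}), we conclude that for the metric
$g$,
\begin{multline}\label{horizontal}
\Tr_{\cV^\perp}\Hess\rho+k\ip{\nabla u}{\nabla\rho}
+(k-1)\frac{|\nabla\rho|^2}\rho\\
\le\frac C{s(y)}+C\int\delta\,d\rho
+C\delta\left(\frac1s+|\Hess\rho|\right).
\end{multline}
By Lemma \ref{size} and (\ref{expo}), the first two terms on the right are
at most $C\eps(x)/s(x)$ if $\kappa$ is small. By semiconcavity, the
distributional Hessian of $\rho$ is a measure whose singular part is
nonpositive, and whose total variation on $B_\alpha\cap U_\tau$ is at most
$Cv/s$. So (\ref{horizontal}) can be integrated against a nonnegative test
function.

We treat the vertical trace weakly. Let $\Pi$ be the orthogonal projection
onto $\cV$. The horizontal part of $\operatorname{div}\Pi$ is
$-k\nabla u+O(\delta)$, and $\Pi\nabla\rho=O(\delta/s)$. Hence for a
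Lipschitz test function $\psi$,
\begin{align*}
\int\psi\,\Tr_\cV\Hess\rho
&=-\int\ip{\Pi\nabla\psi+\psi\operatorname{div}\Pi}{\nabla\rho}\\
&=k\int\psi\ip{\nabla u}{\nabla\rho}
+O(\delta v/s)\sup(|\psi|+|\nabla\psi|).
\end{align*}
Take $\psi=k\rho^{k-1}\phi$ and combine this with (\ref{horizontal}).
Since $\triangle h=k\rho^{k-1}(\triangle\rho+(k-1)|\nabla\rho|^2/\rho)$,
the theorem follows.
\end{proof}

\begin{corollary}\label{limit}
Along a deep sequence, $s(x_i)\rho$ subconverges to a positive function
$\rho$ on the limit. It satisfies $\sigma\rho\le C$, and
$|\nabla\rho|=1/\sigma$ almost everywhere. The function $h=\rho^k$ is
superharmonic, and is not harmonic near any point of $Z$.
\end{corollary}

\begin{proof}
Off $Z$ the convergence is locally uniform. By semiconcavity the gradients
converge almost everywhere. The limit is invariant, so $d\rho$ has the
same norm for $g$ and $\widehat g$. Theorem \ref{almost} shows that $h$ is
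superharmonic off $Z$. It is positive and $Z$ has codimension two, so it
is superharmonic everywhere. Its gradient is unbounded near $Z$.
\end{proof}

Before the limit is taken, $s\rho\le C(1+|\log r|)$ and
$s|\nabla\rho|\le C/r$ in the coordinates of (\ref{transverse}). These
bounds give uniform integrability. Hence the normalized vector fields
$h^{\theta-1}\nabla h$, with $\theta\in[0,1]$, converge in $L^1_{loc}$. Put
\[
b_\alpha(\theta)=\frac1{(s^{-k\theta}v)(x_\alpha)}
\int_Eh^{\theta-1}\ip{\nabla\phi_\alpha}{\nabla h}\dvol.
\]

\begin{corollary}\label{cells}
1. Given $\theta_0<1$, there is some $c>0$ so that
$b_\alpha(\theta)\ge c$ whenever $\theta\in[0,\theta_0]$ and $d(x_\alpha)$
is large.\\
2. As $d(x_\alpha)\to\infty$ we have $b_\alpha(\theta)\ge-o(1)$, uniformly
in $\theta\in[0,1]$.\\
3. There are $\tau,c>0$ with the following property. If $d(x_\alpha)$ is
large and $B_\alpha\not\subset U_\tau$ then some cell $B_\beta$ that meets
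$B_\alpha$ has $b_\beta(\theta)\ge c$ for all $\theta\in[0,1]$.
\end{corollary}

\begin{proof}
In a limit, $-\operatorname{div}(h^{\theta-1}\nabla h)$ is a nonnegative
measure. If $\theta<1$ then it dominates
$(1-\theta)h^{\theta-2}|\nabla h|^2$, so it has full support. If
$\theta=1$ then its support contains $Z$. Each statement now follows by
contradiction. In part 3, choose $\beta$ so that $\phi_\beta\ge c$ at a
point of $B_\alpha-U_\tau$.
\end{proof}

\section{Growth of the end}

In this section we show that $E$ has subexponential growth. We then show
that $\ell_2$ is bounded by a power of $v$ if there is no limit of rank
one. The way in which we combine the estimates for different ranks is in
the spirit of the systems of inequalities of Eskin-Margulis-Mozes
\cite{EMM}.

For a set $\cC$ of cells, let $\partial\cC$ consist of those members that
meet a cell not in $\cC$.

\begin{lemma}\label{iso}
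Let $w$ be tame. Suppose that a vector field $X$ satisfies
\[
\int_E\ip{\nabla\phi_\alpha}{X}\ge c\,w(x_\alpha),\qquad
\int_{B_\alpha}|X|\le Cw(x_\alpha)
\]
for all cells in $\cC$. Then there are $\lambda>0$ and $C'<\infty$,
depending only on these constants and the tameness constant, so that
\[
\sum_\cC aw\le C'\sum_{\partial\cC}aw
\]
whenever $a$ is $\lambda$-slow and $\sum_\cC aw<\infty$.
\end{lemma}

\begin{proof}
Multiply the first inequality by $a_\alpha$ and sum over $\cC$. On a cell
$B_\beta$ of $\cC$, the vector $\sum_\cC a_\alpha\nabla\phi_\alpha$ has
norm at most $Ca_\beta$. If the cell is not in $\partial\cC$ then its norm
is at most $C\lambda a_\beta$, because $\sum_\alpha\nabla\phi_\alpha=0$.
For small $\lambda$, the terms of the second kind can be absorbed.
\end{proof}

\begin{theorem}\label{growth}
For every $b>0$ we have $\sum v^b<\infty$. Equivalently,
$\int_Ev^{-\theta}\dvol<\infty$ for every $\theta<1$.
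\end{theorem}

\begin{proof}
Fix $\theta_0<1$ and $\beta\in(\frac23,1)$. Choose $b'>0$ with
$\beta(1+b')<1$. Put
\[
W_1=\ell_1^{-1},\qquad W_2=(\ell_1\ell_2)^{-\beta},\qquad
W=\max(W_1,W_2).
\]
We apply Section \ref{distance} with $k=1$ to
$\Omega_1=\{\ell_2>\ell_1^{1/2}\}$, and with $k=2$ to
$\Omega_2=\{\ell_2<\ell_1^{b'}\ell_3\}$. Let $d_1$ and $d_2$ be the
corresponding functions $d$.

Suppose that $0<\lambda\le\theta\le\theta_0$ and
$\sum W^{\theta-\lambda}v<\infty$. For $M>1$, put
$a=\min(1,(M/W)^\lambda)$. Then $a$ is $C\lambda$-slow and
$S=\sum aW^\theta v$ is finite. We take $\lambda$ below a threshold that
is independent of $\theta$ and $M$. Corollary \ref{cells} and Lemma
\ref{iso} give some $R<\infty$ so that
\[
S\le C\sum_{d_1\le R}aW_1^\theta v+C\sum_{d_2\le R}aW_2^\theta v.
\]
By Lemma \ref{tubes}, we can fix $t>0$ so that the cells with $\ell_3<t$
contribute at most $S/2$ to the right-hand side.

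Where $d_1\le R$ we have $\ell_2\le C\ell_1^{1/2}$, so
$W_1\le CW^{2/(3\beta)}$. Where $d_2\le R$ and $\ell_3\ge t$ we have
$\ell_2\ge c\ell_1^{b'}$, so $W_2\le CW^{\beta(1+b')}$. Both exponents are
less than one, and $W\to\infty$. So outside of a compact set that is
independent of $M$, these cells contribute at most $S/4$. Therefore $S$ is
bounded independently of $M$, and $\sum W^\theta v<\infty$.

Since $E$ has finite volume, we can start from the exponent zero and reach
$\theta_0$ in finitely many steps. As $\beta\theta_0$ can be arbitrarily
close to one, $\sum(\ell_1\ell_2)^b\ell_3<\infty$ for all $b>0$. This
bounds the sum of $v^b$ over the cells outside of the tubes, and over the
mouths. Along each tube $v^b$ decays exponentially. The theorem follows.
\end{proof}

As $\log v$ is Lipschitz, the theorem implies that a ball of radius $R$
around a fixed point of $E$ meets $e^{o(R)}$ cells.

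\begin{theorem}\label{power}
If $E$ has no limit of rank one then $\ell_2\le Cv^b$ for some $b>0$.
\end{theorem}

\begin{proof}
By assumption $\ell_2\to0$. So for $k=1,2$ we can apply Section
\ref{distance} to $\{\ell_{k+1}>\ell_k^{1/2}\}$, and obtain functions
$d_k$, $\sigma_k$, $\rho_k$ and $h_k$. Put $f=\sqrt{h_1h_2}$.

Consider the limit of a sequence that is deep for both sets. There $f$ is
superharmonic, and off the singular orbits
\[
\triangle f=\frac f2\left(\frac{\triangle h_1}{h_1}
+\frac{\triangle h_2}{h_2}\right)
-\frac f4\left|\nabla\log\frac{h_1}{h_2}\right|^2.
\]
We claim that $f$ is not harmonic on any open set. Otherwise, on a smaller
open set $h_2$ is harmonic and $\rho_1$ is a constant multiple of
$\rho_2^2$. Comparing gradients, $\sigma_1$ is a constant multiple of
$\sigma_2/\rho_2$. Apply Lemma \ref{equality} with $k=2$ and
$u=\log\sigma_2$. It gives $(\log\rho_2)'=-u'\ne0$, so
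$(\log\sigma_1)'=2u'$. But $\sigma_1$ is the length of one of the two
commuting Killing fields, so $L_\nu^\circ=0$ gives $(\log\sigma_1)'=u'$.
This proves the claim.

As in Corollary \ref{cells}, it follows that Lemma \ref{iso} applies to
$X=\nabla f$ and $w=\ell_2^{1/2}\ell_3$, on the cells where $d_1$ and
$d_2$ are both large. Take $a=\min(v^{-\lambda},Mv^\lambda)$ with
$\lambda$ small. By Theorem \ref{growth}, $\sum aw<\infty$. We obtain
\[
\sum aw\le C\sum_{d_1\le R}aw+C\sum_{d_2\le R}aw.
\]
In the first sum on the right, $\ell_2\le C\ell_1^{1/2}\le Cv^{1/6}$. Its
terms are thus at most $Cv^{1/12-\lambda}$, and it is bounded
independently of $M$. In the second sum, $\ell_3\le C\ell_2^{1/2}\to0$. By
Lemma \ref{tubes}, all but a fixed finite set of its terms can be
absorbed. Letting $M\to\infty$ gives
$\sum v^{-\lambda}\ell_2^{1/2}\ell_3<\infty$. As $\ell_2\le\ell_3$, we
conclude that $\ell_2^{3/2}\le Cv^\lambda$.
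\end{proof}

\section{The geometry at infinity}

In this section we sum the inequality of Theorem \ref{almost} and prove
Theorem \ref{main}. We finish with examples.

\begin{theorem}\label{flux}
Let $k\in\{1,2\}$ and suppose that $\ell_k\le Cv^b$ for some $b>0$. Put
$s^k=\ell_1\cdots\ell_k$.\\
1. We have $\vol\{s^k<t\}\le Ct$.\\
2. For each $\eta>0$, we have $\int_{E_\eta}s^{-k}\dvol<\infty$.\\
3. Every limit of rank $k$ is as in Theorem \ref{rigid}. Its orbit space
is $\R\times N$, where $N$ is a complete orbifold of dimension $3-k$ and
volume at most $C$. If there is such a limit then
$\vol\{s^k<t\}\ge ct$ for small $t$.
\end{theorem}

\begin{proof}
Apply Section \ref{distance} to $\Omega=\{\ell_{k+1}>\ell_k^{1/2}\}$. Take
$\tau$ from Corollary \ref{cells} and $\kappa$ from Theorem \ref{almost}.
We first show that
\begin{equation}\label{summable}
\sum\eps m<\infty.
\end{equation}
The function $\log(\ell_{k+1}/\ell_k^{1/2})$ is Lipschitz, and is bounded
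above on $E-\Omega$. Since $m\le C\ell_{k+1}$, it follows that
$e^{-\kappa d}m\le C\ell_k^c$. The second term in (\ref{error}) is also at
most $C\ell_k^c$, because $\log\ell_k$ is Lipschitz. Now (\ref{summable})
follows from the hypothesis and Theorem \ref{growth}.

Let $\cC$ be the set of cells with $d(x_\alpha)\ge R$, for a large fixed
$R$. By (\ref{summable}), $m$ is summable over $\partial\cC$ and over the
complement of $\cC$. Let $\cG$ consist of the cells of $\cC$ that lie in
$U_\tau$. For $\theta<1$, Theorem \ref{growth} shows that the series
\[
\sum_\cC b_\alpha(\theta)\,s^{-k\theta}v
=\int_Eh^{\theta-1}\Big\langle\nabla\sum_\cC\phi_\alpha,\nabla h
\Big\rangle\dvol
\]
converges absolutely. The right-hand side is at most
$C\sum_{\partial\cC}m$. On the left, a cell of $\cG$ contributes at least
$-C\eps m$, by Theorem \ref{almost}. A cell of $\cC-\cG$ contributes at
least $-o(1)s^{-k\theta}v$, where $o(1)$ is small for large $R$. Unless it
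lies in $\partial\cC$, it meets a cell of $\cC$ that contributes at least
$cs^{-k\theta}v$. It follows that $\sum_{\cC-\cG}s^{-k\theta}v$ is bounded
independently of $\theta$. Letting $\theta\to1$, we see that $m$ is
summable over all of the cells that are not in $\cG$.

Put $\chi=\sum_\cG\phi_\alpha$. On its support,
$h\asymp|\nabla h|\asymp s^{-k}$. Hence
$\int_E|\nabla\chi||\nabla h|<\infty$. Let $\psi_M$ be the continuous
function that equals one on $[0,M]$, is linear on $[M,2M]$ and vanishes
on $[2M,\infty)$. Put
\[
\mu_\alpha(M)=\int_E\ip{\nabla(\phi_\alpha\psi_M(h))}{\nabla h},\qquad
\Phi(M)=\frac1M\int_{\{M<h<2M\}}\chi|\nabla h|^2.
\]
Then
\begin{equation}\label{balance}
\Phi(M)+\sum_\cG\mu_\alpha(M)=\int_E\psi_M(h)\ip{\nabla\chi}{\nabla h},
\end{equation}
where the sum is finite. The right-hand side converges as $M\to\infty$. By
Theorem \ref{almost}, $\mu_\alpha(M)\ge-C\eps m$. So $\Phi$ is bounded,
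which gives part 1 after summing over dyadic values of $M$.

Put $\mu_\alpha=\int_E\ip{\nabla\phi_\alpha}{\nabla h}$. Letting
$M\to\infty$ in (\ref{balance}) gives $\sum_\cG|\mu_\alpha|<\infty$.
Define $n_\alpha=|\mu_\alpha|+(\eps m)(x_\alpha)$ for cells in $\cG$, and
$n_\alpha=m(x_\alpha)$ for the other cells. Then
$\sum_\alpha n_\alpha<\infty$. Suppose that a sequence $x_i$ satisfies
\begin{equation}\label{small}
\frac1{m(x_i)}\sum_{d(x_\alpha,x_i)\le R'}n_\alpha\longrightarrow0
\qquad\text{for every }R'<\infty.
\end{equation}
Then it is deep, and in its limit the nonnegative measure $-\triangle h$
vanishes. By Corollary \ref{limit}, Theorem \ref{rigid} applies.

Consequently, given $\eta>0$ there is some $R'<\infty$ so that every
$x\in E_\eta$ has $m(x)\le R'\sum_{d(x_\alpha,x)\le R'}n_\alpha$. Summing
over the cells that meet $E_\eta$ proves part 2.

Along a sequence of rank $k$ we have $m(x_i)\ge c$, so (\ref{small})
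holds. In the limit $\fa=\fn$ and $Z=\emptyset$. The orbit space is
therefore a complete orbifold on which $\log\rho$ has a nonzero parallel
gradient. It splits as $\R\times N$. The collapsing orbits have volume
asymptotic to $\sigma^k$, so $\sigma^{-k}\dvol$ converges to the
Riemannian measure of the orbit space. Applying part 1 to the sets that
approximate compact pieces of $[0,1]\times N$, we get $\vol(N)\le C$.

Finally, apply Theorem \ref{almost} to
$\phi_\alpha\cdot(\psi_{M'}-\psi_M)(h)$ with $M'>M$. These functions are
nonnegative and are supported in $\{h\ge M\}$. By (\ref{summable}) and
(\ref{balance}), $\Phi(M')\le\Phi(M)+o(1)$ as $M\to\infty$, uniformly in
$M'$. Hence $\Phi$ has a limit. If $x_i$ is a sequence of rank $k$ then
$\Phi(\frac23h(x_i))\ge c\,m(x_i)$, so this limit is positive. This gives
the lower volume bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
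We always have $\ell_1\le Cv^{1/3}$. So Theorem \ref{flux} applies with
$k=1$, and gives part 2.

Suppose that there is no limit of rank one. By Theorem \ref{power},
Theorem \ref{flux} applies with $k=2$. In a limit of rank two, $N$ is then
a circle or a closed interval. Let $L$ be the length of the circle, or
twice the length of the interval. By the formula for $G$ in the proof of
Theorem \ref{rigid}, the monodromy of $\fa$ around the corresponding
closed geodesic has real eigenvalues of absolute values
$e^{\pm L/\sqrt2}$. It is a limit of matrices that are conjugate to
elements of $\GL(2,\Z)$. The trace $2\cosh(\sqrt2L)$ of its square is thus
an integer, so it is at least three.

Hence $L\ge c$. Now $\ell_3\asymp s^{-2}v$ is comparable, along the
sequence, to the area of a unit ball in $\R\times N$. So there is some
$c_1>0$ with $\liminf\ell_3(x_i)\ge2c_1$ along every sequence of rank two.
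Along sequences of rank three, $\ell_3\to0$. It follows that
$\ell_3\ne c_1$ outside of a compact smooth domain. The complement of this
domain has finitely many unbounded components.

On a component with $\ell_3<c_1$, we have $\ell_3\to0$. The mouths of its
tubes lie in a compact set. So up to a compact set it is a finite union of
infinite tubes, and Theorem \ref{infinite} applies.

On a component with $\ell_3>c_1$, every limit has rank two and is locally
$H^2\times H^2$. The smooth function $-\log\sigma$ is proper, and the norm
of its gradient tends to $1/\sqrt2$. So the component has finitely many
ends, each of the form $Y\times[0,\infty)$. The level sets $Y$ collapse
with bounded curvature to the spaces $N$. Pass to a double cover if
necessary, to orient the line field that approximates $\partial_y$. Then
$Y$ fibers over a circle with flat fibers \cite{Fukaya2}. A finite cover
is a torus bundle, and its monodromy is Anosov by the eigenvalue
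computation above. This is case (c).
\end{proof}

\begin{example}\label{ex1}
The cusps of finite-volume real hyperbolic four-manifolds and complex
hyperbolic surfaces are of types (a) and (b). A cusp of a Hilbert modular
surface is of type (c). In upper half-plane coordinates on
$H^2\times H^2$, its collapsing tori have area proportional to
$(y_1y_2)^{-1}$. The harmonic function $\rho^2$ of Theorem \ref{rigid} is
a multiple of $y_1y_2$.
\end{example}

\begin{example}\label{ex2}
Let $E=\Sigma_1\times\Sigma_2$, where $\Sigma_1$ and $\Sigma_2$ are
noncompact hyperbolic surfaces of finite area. Then $E$ has one end, and
part 2 of Theorem \ref{main} applies. The limits of rank one are
$\R\times\Sigma_1$ and $\R\times\Sigma_2$. There is also a limit of rank
two, with orbit space $\R^2$. Thus the orbifold $\Sigma$ in part 2 need
not be compact or unique, and the rank need not be constant along an end.
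\end{example}

\end{document}
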